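# The isomorphism problem for tensor algebras of C\*-correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Muhly–Solel isomorphism problem: the tensor algebras of two C\*-correspondences are isometrically isomorphic if and only if the correspondences are unitarily equivalent. We also classify all tensor algebras up to Banach algebra isomorphism, and all Hardy algebras of W\*-correspondences up to weak\* continuous isomorphism. No aperiodicity, commutativity, separability or finiteness is assumed. As a consequence, semicrossed products of arbitrary unital C\*-dynamical systems are isomorphic as algebras exactly when the systems are outer conjugate. The multivariable version of this result answers a question of Katsoulis and Ramsey.

## 1. Introduction

A *C\*-correspondence* over a C\*-algebra $A$ is a right Hilbert $A$-module $X$ with a nondegenerate left action of $A$ by adjointable operators. Its *tensor algebra* $\mathcal T_+(X)$ is the norm-closed algebra generated by $A$ and the creation operators on the Fock module $\bigoplus_{n\ge0}X^{\otimes n}$ [MS1]. Graph tensor algebras and semicrossed products are examples.

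Let $Y$ be a correspondence over $B$. Consider pairs consisting of a Banach algebra isomorphism $\alpha:A\to B$ and a linear bijection $V:X\to Y$ with $V(axa')=\alpha(a)V(x)\alpha(a')$.

* $X$ and $Y$ are *unitarily equivalent* if there is such a pair with $\alpha$ a \*-isomorphism and $\langle Vx,Vx'\rangle=\alpha(\langle x,x'\rangle)$.
* They are *similar* if there is such a pair for which the tensor powers of $V$ extend to bounded invertible maps $V_n:X^{\otimes n}\to Y^{\otimes n}$ with $\sup_n\|V_n^{\pm1}\|<\infty$.

In a similarity we do not require $\alpha$ to preserve adjoints. For commutative $A$ it does so automatically, and the definition is then that of Dor-On [Do].

### Previous results

The isomorphism problem of Muhly and Solel asks whether $\mathcal T_+(X)$ determines $X$; see [MS2] and the introduction of [KR]. To my knowledge, the best previous results are the following.

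* **Isometric or completely isometric isomorphisms.** The answer is yes for aperiodic correspondences (Muhly–Solel [MS2]), for graphs (Solel [So], Katsoulis–Kribs [KK]) and for weighted partial systems (Dor-On [Do]). It is also yes for unital multivariable C\*-dynamical systems (Katsoulis–Ramsey [KR], following [DKak, KaK]).
* **Bounded or algebraic isomorphisms.** The known classifications concern special correspondences over commutative algebras. They include graphs [KK], semicrossed products [DK], weighted partial systems [Do], and multivariable systems without fixed points [Bi]. Katsoulis and Ramsey ask whether their theorem holds for algebraic isomorphisms [KR, §3].
* **Weak\* closed algebras.** Katsoulis and Kribs [KK] classified free semigroupoid algebras of graphs up to weak\* bicontinuous isomorphism.

### New results

Let $X$ and $Y$ be arbitrary C\*-correspondences over $A$ and $B$. An isomorphism of their tensor algebras is *graded* if it maps $X^{\otimes n}$ onto $Y^{\otimes n}$ for every $n\geq0$.

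**Main Theorem.** *Let $\phi:\mathcal T_+(X)\to\mathcal T_+(Y)$ be an algebra isomorphism with $\|\phi^{\pm1}\|\le L$. Then there is a graded isomorphism $\psi$ between these algebras with $\|\psi^{\pm1}\|\le L^3$.*

**Theorem A.** *$\mathcal T_+(X)$ and $\mathcal T_+(Y)$ are isometrically isomorphic if and only if $X$ and $Y$ are unitarily equivalent. In that case they are completely isometrically isomorphic.*

**Theorem B.** *$\mathcal T_+(X)$ and $\mathcal T_+(Y)$ are isomorphic as Banach algebras if and only if $X$ and $Y$ are similar. In that case they are completely boundedly isomorphic.*

Similarity is strictly weaker than unitary equivalence [Do]. The difference disappears for *proper* correspondences, meaning those whose left action is by compact operators.

**Theorem C.**

1. *If $X$ and $Y$ are proper, their tensor algebras are isomorphic as Banach algebras if and only if $X$ and $Y$ are unitarily equivalent.*
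2. *The tensor algebras of two unital multivariable C\*-dynamical systems are isomorphic as algebras if and only if the systems are unitarily equivalent after a conjugation. In particular, semicrossed products of unital C\*-algebras by unital \*-endomorphisms are isomorphic as algebras if and only if the endomorphisms are outer conjugate.*

**Theorem D.** *Let $X$ and $Y$ be W\*-correspondences. There is a weak\* continuous algebra isomorphism $H^\infty(X)\to H^\infty(Y)$ if and only if $X$ and $Y$ are unitarily equivalent.*

Theorems B and D extend the two main theorems of [KK] from graphs to all correspondences. Continuity cannot be omitted from either, even for graphs (Example 5.2). Corollary 4.3 treats stable isomorphism.

### Method

The proof in [KR] corrects an isomorphism by a Möbius automorphism. In general there are three obstacles. A bounded isomorphism need not map $A$ to $B$. The constant term of $\phi|_X$ need not be adjointable. It can also have norm one when $\phi$ is isometric.

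Section 3 shows that the constant term is nevertheless an interior point of a Hilbert ball in every irreducible representation. Section 4 assembles these points into an adjointable operator on $X$. Its functional calculus provides rotations that remove the constant term in all irreducible representations at once.

Composing two rotations in this way is the "disc trick" of Davidson, Ramsey and Shalit [DRS], also used in [Do]. The final passage to a graded map follows [MS2, DM, Do]. Lemma 3.4 uses the left ideal argument of Davidson, Katsoulis and Pitts [DKP].

## 2. Preliminaries

Identify $X_n=X^{\otimes n}$ isometrically with its creation operators. Thus $X_0=A$, and $x^*x'=\langle x,x'\rangle$ for $x,x'\in X_n$. We use the following standard facts [MS1, Do].

The Fourier projections $E_n:\mathcal T_+(X)\to X_n$ are contractive, separate points, and satisfy $E_n(ST)=\sum_kE_k(S)E_{n-k}(T)$. Put
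$$E=E_0,\qquad I_n=\bigcap_{k<n}\ker E_k,\qquad I=I_1 .$$
Then $I_n$ is the closed span of the $X_k$ with $k\ge n$, and it equals $\overline{I^n}$.

For $|t|\le1$ there is a contractive endomorphism $\gamma_t$ that multiplies $X_n$ by $t^n$. The family $\gamma_t$ is pointwise norm continuous on $\overline{\mathbb D}$. On the open disc $\mathbb D$, the series $\gamma_t=\sum t^nE_n$ is holomorphic in operator norm. A unitary equivalence of correspondences induces a graded completely isometric isomorphism.

**Lemma 2.1.** *Let $\rho,\rho'$ be bounded homomorphisms from a C\*-algebra $C$ into a Banach algebra.*

(a) *$\|c+\ker\rho\|\le\|\rho\|\,\|\rho(c)\|$ for all $c$. In particular $\rho$ has closed range.*

(b) *If $\|\rho-\rho'\|<1$, then $\ker\rho=\ker\rho'$.*

(c) *If $\rho$ is onto and $\|\rho\|\,\|\rho-\rho'\|<1$, then $\rho'$ is onto.*

*Consequently, in a norm continuous family of such homomorphisms over a connected space, all members have the same kernel, and all are onto if one is.*

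*Proof.* For (a) we may assume that $\rho$ is injective. By Kaplansky's theorem, every algebra norm on a commutative C\*-algebra dominates the C\*-norm. So $\|c\|^2\le\|\rho(c^*c)\|\le\|\rho\|\|c\|\|\rho(c)\|$.

By (a), a nonzero homomorphism on a C\*-algebra has norm at least one. Applying this to $\rho'|_{\ker\rho}$ and $\rho|_{\ker\rho'}$ gives (b). Part (c) follows from (a) by successive approximation. ∎

Let $\hat A$ be a set of representatives of the nonzero irreducible \*-representations of $A$. For $\pi\in\hat A$ acting on $H$, let $Z_\pi$ be the space of bounded operators $\zeta:X\otimes_\pi H\to H$ that intertwine the left actions of $A$. For $\zeta,\eta\in Z_\pi$ the operator $\zeta\eta^*$ is scalar. So $Z_\pi$ is a Hilbert space in the operator norm.

By [MS1, §3], each $\zeta\in Z_\pi$ with $\|\zeta\|\le1$ defines a completely contractive representation $\pi_\zeta$ of $\mathcal T_+(X)$ by
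$$\pi_\zeta|_A=\pi,\qquad \pi_\zeta(x)h=\zeta(x\otimes h).$$
Note that $\pi_0=\pi E$ and $\pi_\zeta\gamma_t=\pi_{t\zeta}$.

We write $\sim$ for similarity of representations. By Schur's lemma, $\pi_\zeta\sim\pi'_{\zeta'}$ implies $\pi=\pi'$ and $\zeta=\zeta'$. For a bounded homomorphism $\rho:A\to B(H')$, let $\bar\rho$ be its weak\* continuous extension to $A^{**}$. This is a homomorphism, and passing to extensions preserves norms and distances.

**Lemma 2.2.** *Let $\pi\in\hat A$ act on $H$.*

(a) *If $\tau:X\to B(H,H')$ is bounded and linear and $\tau(xa)=\tau(x)\pi(a)$, then $x\otimes h\mapsto\tau(x)h$ defines an operator $X\otimes_\pi H\to H'$ of norm $\|\tau\|$.*

(b) *Every bounded representation of $\mathcal T_+(X)$ extending $\pi$ equals $\pi_\zeta$ for some $\|\zeta\|\le1$. Moreover $\|\pi_\zeta|_{X_n}\|=\|\zeta\|^n$.*

(c) *A bounded homomorphism $\rho:A\to B(H')$, $H'\neq0$, is similar to an element of $\hat A$ if and only if $\bar\rho$ is onto. If $\rho=S\pi(\cdot)S^{-1}$, then $\|S\|\|S^{-1}\|=\|\rho\|$.*

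(d) *Let $(\rho_t)_{t\in\mathbb D}$ be a norm holomorphic family of bounded representations of $\mathcal T_+(X)$ on $H'$, with $\rho_{t_0}|_A\sim\pi$ for some $t_0$. Then $\rho_t\sim\pi_{g(t)}$ for a holomorphic map $g$ from $\mathbb D$ to the closed unit ball of $Z_\pi$.*

*Proof.* (a) Since $x(\langle x,x\rangle+\varepsilon)^{-1/2}$ has norm at most one, letting $\varepsilon\to0$ gives $\|\tau(x)h\|\le\|\tau\|\|x\otimes h\|$. By Kadison transitivity, every finite sum of elementary tensors is an elementary tensor. The reverse norm inequality is clear.

(b) By (a), the restriction to $X$ corresponds to some $\zeta\in Z_\pi$, and the restriction to $X_n$ corresponds to $\zeta^{(n)}=\zeta(1\otimes\zeta^{(n-1)})$. Inductively $\zeta^{(n)}\zeta^{(n)*}=\|\zeta\|^{2n}1$. Boundedness therefore forces $\|\zeta\|\le1$.

(c) If $\bar\rho$ is onto, then $A^{**}/\ker\bar\rho$ is a factor with a minimal idempotent, so it is of type I. Hence $\bar\rho=\kappa\circ\overline{\pi'}$ for some $\pi'\in\hat A$ and some algebra isomorphism $\kappa:B(H_{\pi'})\to B(H')$. Every such $\kappa$ is implemented by an invertible operator. The converse is clear. The norm formula follows from Kaplansky density and $\|\operatorname{Ad}S\|=\|S\|\|S^{-1}\|$.

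(d) By Lemma 2.1, every $\bar\rho_t$ is onto and has kernel $\ker\bar\pi$. So $\bar\rho_t=\kappa_t\bar\pi$, where the isomorphisms $\kappa_t=\operatorname{Ad}G_t$ depend holomorphically on $t$. Fix $t_1$ and a unit vector $e\in H$. Put $S_th=\kappa_t(he^*)G_{t_1}e$, where $he^*$ is the rank one operator. Then $S_t$ is holomorphic, is a scalar multiple of $G_t$, and is invertible near $t_1$. By (b), $S_t^{-1}\rho_t(\cdot)S_t=\pi_{g(t)}$ near $t_1$, and $g$ is holomorphic there by (a). The local definitions agree because $g(t)$ is unique. ∎

**Lemma 2.3.** *Let $\mathcal M$ be a weak\* closed subalgebra of a von Neumann algebra, and let $M\subseteq\mathcal M$ be a weak\* closed \*-subalgebra. Let $E:\mathcal M\to M$ be a weak\* continuous homomorphism fixing $M$. Let $\mathcal J$ be a weak\* closed ideal of $\mathcal M$, and let $\varepsilon>0$. Then there are a central projection $c\in M$ and an element $T_0\in\mathcal J$ such that*
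$$\|cE(T)\|\le\varepsilon\|T\|\quad(T\in\mathcal J),\qquad E(T_0)=1_M-c,\qquad\|T_0\|\le1/\varepsilon .$$

*Proof.* Call a projection $p\in M$ *liftable* if $p=E(T)$ for some $T\in\mathcal J$ with $\|T\|\le1/\varepsilon$. Liftability passes to subprojections and to equivalent projections, using $vTv^*$. It passes to orthogonal sums, using $\sum p_iT_ip_i$.

Let $p$ be the sum of a maximal orthogonal family of nonzero liftable projections, and let $c$ be the central support of $1-p$. Then $1-c\le p$ is liftable. By comparison of projections and maximality, no nonzero projection under $c$ is liftable.

Suppose that $T\in\mathcal J$, $\|T\|\le1$, and $a=cE(T)$ has norm greater than $\varepsilon$. The spectral projection $q$ of $aa^*$ for $(\varepsilon^2,\infty)$ is nonzero and lies under $c$. Also $q=ab$ for some $b\in M$ with $\|b\|\le1/\varepsilon$. So $q=E(cTb)$ is liftable, a contradiction. ∎

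## 3. Every irreducible representation is regular

Let $\phi$ be as in the Main Theorem, and use it to identify the two algebras. We obtain one algebra $\mathcal T$ with two gradings. It has a norm $\|\cdot\|$ from $X$ and a norm $\|\cdot\|'$ from $Y$, each at most $L$ times the other. Norms of maps on $\mathcal T$ refer to $\|\cdot\|$.

The objects for $Y$ corresponding to $\gamma_t,E_n,E,I_n,I$ are denoted by $\delta_t,F_n,F,J_n,J$. The representations attached to $\sigma\in\hat B$ are denoted by $\sigma_z$. Everything we prove also holds with the two gradings interchanged.

By Lemma 2.2(c), if $\pi_\zeta\sim\sigma_z$ then
$$L^{-1}\|\sigma_z(T)\|\le\|\pi_\zeta(T)\|\le L\|\sigma_z(T)\|\qquad(T\in\mathcal T).\tag{3.1}$$

Define endomorphisms of $A$ by
$$\theta_t=E\delta_t|_A\qquad(|t|\le1).$$
Then $\theta_1=\mathrm{id}$ and $\theta_0=E|_B\circ F|_A$. If $a\in A\cap J$, then $\theta_0(a)=0$. By Lemma 2.1, $\theta_t(a)=0$ for all $t\in\mathbb D$. Letting $t\to1$ gives
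$$A\cap J=0.\tag{3.2}$$

**Definition.** We call $\pi\in\hat A$ *regular* if $\pi_0\sim\sigma_z$ for some $\sigma\in\hat B$ and some $\|z\|<1$. The pair $(\sigma,z)$ is then unique, and we put $r(\pi)=\|z\|$.

For regular $\pi$, (3.1) and Lemma 2.2(b) give
$$\|\pi_0F_n\|\le L^2r(\pi)^n.\tag{3.3}$$
For $0\le r<1$ and $|t|\le1$, put
$$m_r(t)=\frac{1-t}{1-r^2t}.$$

**Lemma 3.1.** *Suppose that $\pi_0\sim\sigma_z$ with $r=\|z\|<1$. There is a unique $w=w_\pi\in Z_\pi$ with $\sigma_0\sim\pi_w$. It satisfies $\|w\|=r$ and*
$$\sigma_{tz}\sim\pi_{m_r(t)w},\qquad\pi_{tw}\sim\sigma_{m_r(t)z}\qquad(|t|\le1).$$

*Proof.* The case $r=0$ is trivial. Otherwise apply Lemma 2.2(d) to the family $\sigma_{sz/r}=\sigma_{z/r}\delta_s$, $s\in\mathbb D$. We get $\sigma_{sz/r}\sim\pi_{g(s)}$ with $\|g\|\le1$ and $g(r)=0$. By the Schwarz lemma,
$$g(s)=\frac{r-s}{1-rs}\,k(s)$$
with $k$ holomorphic and $\|k\|\le1$. So $w=g(0)$ satisfies $\sigma_0\sim\pi_w$ and $\|w\|\le r$. Also $w\ne0$, since otherwise $\sigma_0\sim\sigma_z$.

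The same argument with the gradings interchanged gives $\pi_0\sim\sigma_{z'}$ with $\|z'\|\le\|w\|$. By uniqueness $z'=z$, so $\|w\|=r$ and $\|k(0)\|=1$. Since $Z_\pi$ is a Hilbert space, the maximum principle shows that $k$ is constant. Taking $s=rt$ gives the first formula. The second follows by symmetry. ∎

For $0<s<1$ define closed ideals of $A$ by
$$P_s=\bigcap\{\ker\pi:\pi\text{ regular},\ r(\pi)\le s\},\qquad D_s=\bigcap\{\ker\pi:\pi\text{ regular},\ r(\pi)>s\}.$$
An empty intersection is $A$. The ideals $D_s$ increase with $s$.

**Lemma 3.2.** *$E(J)\subseteq\overline{\bigcup_sD_s}$.*

*Proof.* Since $Y$ generates $J$, it suffices to treat $E(y)$ for $y\in Y$. Let $\pi$ be regular, with $\sigma,z,w,r$ as in Lemma 3.1, and let $0<t<1$. Three applications of (3.1) give
$$m_r(t)\|\pi E(y)\|\le L\|\sigma_{m_r(t)z}(y)\|\le L^2\|\pi_w(\gamma_ty)\|\le L^3\|F\gamma_t(y)\|'.$$
The right side does not depend on $\pi$. It tends to $0$ as $t\uparrow1$, because $F(y)=0$.

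Given $\eta>0$, fix $t<1$ making the right side at most $\eta/2$. Since $m_r(t)\to1$ as $r\to1$, there is $s<1$ such that $\|\pi E(y)\|\le\eta$ whenever $r(\pi)>s$. This says that $\|E(y)+D_s\|\le\eta$. ∎

From now on, $\varepsilon=1/(2+L^2)$.

**Lemma 3.3.** *If $\pi\in\hat A$ and $\|\pi_0|_{J_n}\|\le\varepsilon$ for some $n\ge1$, then $\pi$ is regular.*

*Proof.* For $\|T\|\le1$, the element $\delta_tT-T$ has norm at most $1+L^2$. It differs from an element of $J_n$ by $\sum_{k<n}(t^k-1)F_kT$, which tends to zero uniformly in $T$ as $t\uparrow1$. Hence, for every bounded linear map $\rho$ on $\mathcal T$,
$$\limsup_{t\uparrow1}\|\rho\delta_t-\rho\|\le(1+L^2)\,\|\rho|_{J_n}\|.\tag{3.4}$$

Taking $\rho=\pi_0$, we find $t\in\mathbb D$ with $\|\pi\theta_t-\pi\|<1$. By Lemma 2.1, $\overline{\pi\theta_t}$ is onto for this $t$, and hence for every $t\in\mathbb D$. Since $\pi\theta_0=\pi_0|_B\circ F|_A$, the extension of $\pi_0|_B$ to $B^{**}$ is onto.

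By Lemma 2.2(b) and (c), $\pi_0\sim\sigma_z$ for some $\sigma\in\hat B$ and $\|z\|\le1$. Restricting to $Y_n\subseteq J_n$ and using (3.1), we get $\|z\|^n\le L^2\varepsilon<1$. ∎

We now use $\mathcal T^{**}$ with its Arens product. For either grading, it is a weak\* closed subalgebra of the bidual of the C\*-algebra generated by the corresponding tensor algebra. Its product and weak\* topology do not depend on the choice of grading. We keep the names $E$ and $E_1$ for the second adjoints, and write $\mathcal J_n$ for the weak\* closure of $J_n$.

**Lemma 3.4.** *If $T\in\mathcal N:=\bigcap_n\mathcal J_n$, then $E(T)x=0$ for all $x\in X$.*

*Proof.* Let $\mathcal C$ be the C\*-algebra generated by $\mathcal T_+(Y)$. The space $\mathcal N$ is a weak\* closed two-sided ideal of $\mathcal T^{**}$. Since $y^*J_{n+1}\subseteq J_n$ for $y\in Y$, it is also a left ideal of $\mathcal C^{**}$. Hence $\mathcal N=\mathcal C^{**}p$ for a projection $p\in\mathcal N$.

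The inclusions $p\mathcal T^{**}\subseteq\mathcal N\subseteq\mathcal T^{**}$ give $p\mathcal T^{**}=p\mathcal C^{**}p$. This is a von Neumann algebra, so its weak\* closed ideal $p\mathcal T^{**}\cap\ker E$ has a unit $e$. For $x\in X$ the element $px$ lies in this ideal, so $px=epx$.

We have $E_1(Sx)=E(S)x$ for every $S\in\mathcal T^{**}$. Therefore $E(p)x=E(e)E(p)x=0$. Finally, $T=Tp$ for $T\in\mathcal N$. ∎

**Proposition 3.5.** *Every $\pi\in\hat A$ is regular.*

*Proof.* Let $K$ be the intersection of the kernels of the regular representations. We first show that $K=0$.

Apply Lemma 2.3 to $A^{**}\subseteq\mathcal T^{**}$, with the norm coming from $X$, and to the ideal $\mathcal J_n$. We obtain central projections $c_n\in A^{**}$ and elements $T_n\in\mathcal J_n$ with
$$\|c_nE|_{\mathcal J_n}\|\le\varepsilon,\qquad E(T_n)=1-c_n,\qquad\|T_n\|\le1/\varepsilon .$$
Let $K_n=\{a\in A:c_na=0\}$. If $\pi\in\hat A$ annihilates $K_n$, then $\|\pi(a)\|\le\|c_na\|$ for all $a\in A$. So $\pi$ is regular by Lemma 3.3. A closed ideal is the intersection of the primitive ideals containing it, and hence $K\subseteq K_n$.

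Thus $k=kE(T_n)$ for all $k\in K$ and all $n$. A weak\* cluster point $T$ of $(T_n)$ belongs to $\mathcal N$ and satisfies $k=kE(T)$. Lemma 3.4 gives $KX=0$, and therefore $KI=0$. For $k\in K$ and $S\in J$ it follows from (3.2) that
$$kE(S)=kS\in A\cap J=0 .$$
If some $\pi\in\hat A$ had $\pi(K)\ne0$, irreducibility would give $\pi E(J)=0$. Then $\pi$ would be regular by Lemma 3.3, contradicting the definition of $K$. So $K=0$.

Now let $\pi\in\hat A$ be arbitrary. If $\pi E(J)=0$, then $\pi$ is regular. Otherwise $\pi(D_s)\neq0$ for some $s$, by Lemma 3.2. Since $P_s\cap D_s=K=0$ and $\ker\pi$ is prime, $\pi(P_s)=0$. Thus $\|\pi(a)\|$ is at most the supremum of $\|\pi'(a)\|$ over the regular $\pi'$ with $r(\pi')\le s$.

By (3.3), $\|\pi_0F_n\|\le L^2s^n$ for all $n$. Hence $\pi_0=\sum_n\pi_0F_n$ and
$$\|\pi_0|_{J_n}\|\le L^2s^n/(1-s).$$
Lemma 3.3 applies for large $n$. ∎

By symmetry, every $\sigma\in\hat B$ is regular. Lemma 3.1 therefore gives a bijection $\pi\leftrightarrow\sigma$ between $\hat A$ and $\hat B$, with
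$$\pi_0\sim\sigma_z,\qquad\sigma_0\sim\pi_w,\qquad\|z\|=\|w\|=r(\pi)<1.\tag{3.5}$$

## 4. Construction of a graded isomorphism

**Proposition 4.1.** *Each $\theta_t$, $|t|\le1$, is an automorphism of $A$.*

*Proof.* By (3.3), the map $t\mapsto\pi\theta_t=\sum_n t^n\pi_0F_n|_A$ is norm continuous on the *closed* disc. For each $s<1$, the continuity is uniform over all $\pi$ with $r(\pi)\le s$. Lemma 2.1 gives $\ker\pi\theta_t=\ker\pi$ for every $\pi$. So $\theta_t$ is injective and $\theta_t(D_s)\subseteq D_s$.

For $d\in D_s$ we have $\|d\|=\sup_{r(\pi)\le s}\|\pi(d)\|$. Hence $t\mapsto\theta_t|_{D_s}$ is a norm continuous family of endomorphisms of $D_s$ on $\overline{\mathbb D}$. It is the identity at $t=1$, so $\theta_t(D_s)=D_s$ by Lemma 2.1.

The range of $\theta_t$ is closed, so it contains $E(J)$ by Lemma 3.2. Finally, $a-\theta_t(a)=E(a-\delta_ta)\in E(J)$ for every $a\in A$. So $\theta_t$ is onto. ∎

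**Proposition 4.2.** *There is an adjointable operator $Q$ on $X$, with $0\le Q\le1$ and commuting with the left action of $A$, such that*
$$Q\otimes1=w_\pi^*w_\pi\quad\text{on }X\otimes_\pi H_\pi\qquad\text{for every }\pi\in\hat A.$$

*Proof.* **Step 1: the vectors $w_\pi$ come from a map $X\to A$.** The maps $R_t=\theta_t^{-1}E\delta_t:\mathcal T\to A$ are homomorphisms fixing $A$, and they depend holomorphically on $t\in\mathbb D$.

Fix $\pi$, with $\sigma,z,w,r$ as in (3.5). By Lemma 3.1, $\pi_0\delta_t\sim\sigma_{tz}\sim\pi_{m_r(t)w}$. Write $\pi E\delta_t=\operatorname{Ad}S\circ\pi_{m_r(t)w}$. Restricting to $A$ gives $\pi\theta_t=\operatorname{Ad}S\circ\pi$. Since $E\delta_t=\theta_tR_t$, we conclude that
$$\pi R_t=\pi_{m_r(t)w}.$$

Define bounded maps $W,W_1:X\to A$ by
$$W=R_0|_X,\qquad W_1=W+\tfrac{d}{dt}\big|_{t=0}R_t|_X .$$
The map $W$ is an $A$-bimodule map. Since $m_r'(0)=r^2-1$, we have for every $\pi$
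$$\pi(Wx)h=w(x\otimes h),\qquad\pi(W_1x)=r^2\pi(Wx).\tag{4.1}$$

**Step 2: approximate adjoints.** Let $(e_\lambda)$ be an increasing approximate unit of positive contractions in $\mathcal K(X)$. For a rank one operator $k=x_1\langle x_2,\cdot\rangle$ we have $W(kx)=\langle x_2W(x_1)^*,x\rangle$. Taking sums and norm limits, we find $\xi_\lambda\in X$ with $W(e_\lambda x)=\langle\xi_\lambda,x\rangle$ for all $x$. By (4.1),
$$\xi_\lambda\otimes h=(e_\lambda\otimes1)w^*h,\qquad\pi(W\xi_\lambda)=w(e_\lambda\otimes1)w^*.\tag{4.2}$$

Fix $x\in X$ and define elements of $A$ by
$$b_\lambda=(Wx)^*(W_1x)-(Wx)^*(W\xi_\lambda)(Wx).$$
Since $ww^*=r^21$, we have for every $\pi$
$$\pi(b_\lambda)=\pi(Wx)^*\,w(1-e_\lambda\otimes1)w^*\,\pi(Wx).$$
So $(b_\lambda)$ is a decreasing net of positive elements that tends to zero at every pure state.

We claim that $\ell=\lim\|b_\lambda\|$ is zero. In the quasi-state space of $A$, the sets $\{\omega:\omega(b_\lambda)\ge\ell\}$ are nonempty, compact and decreasing. Their intersection is the set where the affine function $\omega\mapsto\lim_\lambda\omega(b_\lambda)$ takes its maximum value $\ell$. It is a nonempty closed face, so it contains an extreme point. That point is $0$ or a pure state, and hence $\ell=0$.

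**Step 3: convergence.** By (4.1) and (4.2), for every $\pi$ and every unit vector $h$,
$$\|w^*w(x\otimes h)-\xi_\lambda W(x)\otimes h\|^2=\|(1-e_\lambda\otimes1)w^*\pi(Wx)h\|^2\le\|b_\lambda\|.$$
For $\xi\in X$ we have $\|\xi\|=\sup_{\pi,h}\|\xi\otimes h\|$. So the net $\xi_\lambda W(x)$ is Cauchy in $X$. Its limit $Qx$ satisfies $Qx\otimes h=w^*w(x\otimes h)$ for all $\pi$ and $h$.

It follows that $\langle Qx,x'\rangle=(Wx)^*(Wx')=\langle x,Qx'\rangle$, so $Q$ is adjointable. Each $w^*w$ is a positive contraction commuting with $A$, so the same holds for $Q$. ∎

### Proof of the Main Theorem

Define a continuous function $u:[0,1]\to\mathbb T$ by
$$u(s)=\exp\Big(i\arccos\frac{1+s}2\Big).$$
From $u+\bar u=1+s$ we get $u(1-u)=1-su$. Hence
$$u(r^2)\,m_r(u(r^2))=1\qquad(0\le r<1).\tag{4.3}$$

The unitary $u(Q)$ commutes with the left action on $X$. It induces a $\|\cdot\|$-isometric automorphism $\Gamma$ of $\mathcal T$ that fixes $A$ and sends $x$ to $u(Q)x$. In the notation of (3.5), we have $w\,u(w^*w)=u(ww^*)w=u(r^2)w$. Therefore
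$$\pi_{tw}\Gamma=\pi_{u(r^2)tw}\qquad(|t|\le1).$$
By symmetry there is a $\|\cdot\|'$-isometric automorphism $\Delta$ of $\mathcal T$ with $\sigma_z\Delta=\sigma_{u(r^2)z}$ for every pair in (3.5).

Put $\Psi=\Delta\Gamma$, and abbreviate $u(r^2)$ to $u$. By Lemma 3.1 and (4.3),
$$\pi_0\Psi\sim\sigma_z\Delta\Gamma=\sigma_{uz}\Gamma\sim\pi_{m_r(u)w}\Gamma=\pi_w\sim\sigma_0 .$$
Now $I=\bigcap_\pi\ker\pi_0$ and $J=\bigcap_\sigma\ker\sigma_0$. So $\Psi(J)=I$, and hence $\Psi(J_n)=I_n$ for all $n$. Comparing the two norms three times gives
$$L^{-3}\|T\|'\le\|\Psi T\|\le L^3\|T\|'.$$

Using normalized Haar measure on $\mathbb T$, define
$$\psi(T)=\int_{\mathbb T}\gamma_{\bar t}\Psi\delta_t(T)\,dt,\qquad\chi(T)=\int_{\mathbb T}\delta_{\bar t}\Psi^{-1}\gamma_t(T)\,dt .$$
These are linear maps $\mathcal T_+(Y)\to\mathcal T_+(X)$ and $\mathcal T_+(X)\to\mathcal T_+(Y)$ of norm at most $L^3$.

For $y\in Y_n$ we have $\psi(y)=E_n\Psi(y)\in X_n$ and $\Psi(y)-\psi(y)\in I_{n+1}$. The analogous statements hold for $\chi$. It follows that $\psi$ is multiplicative on homogeneous elements, and that
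$$\chi\psi(y)=F_n\Psi^{-1}\psi(y)=F_n(y)=y .$$
Likewise $\psi\chi$ is the identity on each $X_n$. Homogeneous elements span dense subalgebras, so $\psi$ is a graded isomorphism with inverse $\chi$. ∎

### Proof of Theorem A

Taking $L=1$, we obtain a graded isometric isomorphism. Its restriction to the coefficient algebras is an isometric isomorphism of C\*-algebras, and hence a \*-isomorphism. Its restriction to degree one is a surjective isometric bimodule map, which preserves inner products by [La, Theorem 3.5]. The converse was recalled in Section 2. ∎

### Proof of Theorem B

The restrictions of a graded bounded isomorphism to degrees zero and one form a similarity. So the Main Theorem gives one direction.

Conversely, let $(\alpha,V)$ be a similarity. Put $V_0=\alpha$ and $\kappa=\sup_{n\ge0}\|V_n^{\pm1}\|$. The maps $V_n$ define an isomorphism $\psi$ between the algebras of finite sums of homogeneous elements.

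Let $\sigma\in\hat B$. By Lemma 2.2(c), $\sigma\alpha=\operatorname{Ad}S\circ\pi$ with $\pi\in\hat A$ and $\|S\|\|S^{-1}\|\le\kappa$. By Lemma 2.2(a), the formula $x\otimes h\mapsto V_nx\otimes Sh$ defines an operator $X_n\otimes_\pi H_\pi\to Y_n\otimes_\sigma H_\sigma$ of norm at most $\kappa\|S\|$. For the same reason it has an inverse of norm at most $\kappa\|S^{-1}\|$.

The direct sum of these operators over $n$ conjugates $T\otimes_\pi1$ to $\psi(T)\otimes_\sigma1$. The representations $T\mapsto T\otimes_\sigma1$, $\sigma\in\hat B$, together determine all matrix norms on $\mathcal T_+(Y)$. So $\|\psi\|_{cb}\le\kappa^3$. By symmetry, $\|\psi^{-1}\|_{cb}\le\kappa^3$. ∎

Recall that $X$ and $Y$ are *Morita equivalent* if $X\otimes_A\mathcal E\cong\mathcal E\otimes_BY$ for some $A$–$B$ imprimitivity bimodule $\mathcal E$. The next result was known under aperiodicity; see [MS2, EKK]. Let $\mathbb K$ denote the compact operators on $\ell^2$.

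**Corollary 4.3.** *Let $A$ and $B$ be σ-unital. Then $\mathcal T_+(X)\otimes\mathbb K$ and $\mathcal T_+(Y)\otimes\mathbb K$ are isometrically isomorphic if and only if $X$ and $Y$ are Morita equivalent.*

*Proof.* We have $\mathcal T_+(X)\otimes\mathbb K\cong\mathcal T_+(X\otimes\mathbb K)$ completely isometrically [DEG, §2], and $X$ is Morita equivalent to $X\otimes\mathbb K$. Every imprimitivity bimodule between stable σ-unital C\*-algebras is induced by a \*-isomorphism [BGR]. So $X$ and $Y$ are Morita equivalent exactly when $X\otimes\mathbb K$ and $Y\otimes\mathbb K$ are unitarily equivalent. Apply Theorem A. ∎

## 5. Proper correspondences and algebraic isomorphisms

We use Okayasu's polar decomposition [Ok]. Let $\Theta$ be a Banach algebra isomorphism between C\*-algebras, and put $\Theta^\dagger(d)=\Theta^{-1}(d^*)^*$. Then $\Theta^\dagger\Theta$ has spectrum in $(0,\infty)$, its logarithm is a derivation, and
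$$\Theta_0=\Theta\circ(\Theta^\dagger\Theta)^{-1/2}$$
is a \*-isomorphism.

### Proof of Theorem C(1)

By Theorem B it suffices to turn a similarity $(\alpha,V)$ into a unitary equivalence. Since $X$ is proper, the left actions on the two summands give a nondegenerate \*-homomorphism
$$j_X:A\oplus A\to\mathcal K(X\oplus A).$$
Define $j_Y$ likewise. Let $\Theta$ be conjugation by $V\oplus\alpha$. It takes bounded module maps to bounded module maps, and $\Theta j_X=j_Y\circ(\alpha\oplus\alpha)$.

Let $k\in\mathcal K(X\oplus A)$ and let $(a_\lambda)$ be an approximate unit of $A\oplus A$. Then $\Theta(k)=\lim\Theta(k)\,\Theta(j_X(a_\lambda))$. The product $Gk'$ of a bounded module map $G$ and a compact operator $k'$ is compact, as one sees on rank one operators. So $\Theta(k)$ is compact. By symmetry, $\Theta$ is an isomorphism $\mathcal K(X\oplus A)\to\mathcal K(Y\oplus B)$.

Since $j_X$ and $j_Y$ preserve adjoints, $\Theta^\dagger\Theta j_X=j_X\circ(\alpha^\dagger\alpha\oplus\alpha^\dagger\alpha)$. Holomorphic functional calculus respects intertwining relations, so
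$$\Theta_0j_X=j_Y\circ(\alpha_0\oplus\alpha_0).$$
Thus the \*-isomorphism $\Theta_0$ maps the corner
$$X=\overline{j_X(A\oplus0)\,\mathcal K(X\oplus A)\,j_X(0\oplus A)}$$
onto the corresponding corner $Y$. It respects the module actions and inner products through $\alpha_0$. This is a unitary equivalence. ∎

The next lemma extends the automatic continuity argument of [KK] for graphs with no sinks or no sources.

**Lemma 5.1.** *Suppose that $Y$ is full or has injective left action. Then every algebra isomorphism $\phi$ from a Banach algebra onto $\mathcal T_+(Y)$ is bounded.*

*Proof.* Let $\mathfrak S$ be the separating space of $\phi$, that is, the set of limits of sequences $\phi(T_k)$ with $T_k\to0$. Sinclair's stability lemma ([Si]; see [KK, §2]) says that for every sequence $(y_n)$ in $\mathcal T_+(Y)$, the spaces $\overline{y_1\cdots y_n\mathfrak S}$ are eventually constant. The same holds for $\overline{\mathfrak Sy_n\cdots y_1}$.

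If all $y_n\in Y$, these spaces lie in $J_n$, so they are eventually zero. Thus the closed sets $\{(y_k):y_1\cdots y_n\mathfrak S=0\}$ cover the completely metrizable space $Y^{\mathbb N}$. By Baire's theorem one of them has interior. Multilinearity then gives $Y_n\mathfrak S=0$ for some $n$. Likewise $\mathfrak SY_m=0$ for some $m$.

If $Y$ is full, then $YT=0$ implies $BT=0$, and so $T=0$. If the left action is injective, then $TY=0$ implies that each $\langle F_kT,F_kT\rangle$ acts as zero on $Y$, and again $T=0$. In either case induction gives $\mathfrak S=0$, and the closed graph theorem applies. ∎

### Proof of Theorem C(2)

A unital multivariable system consists of unital \*-endomorphisms $\tau_1,\dots,\tau_n$ of a unital C\*-algebra $A$. Its tensor algebra is $\mathcal T_+(X)$, where $X=A^n$ has left action $\operatorname{diag}(\tau_i(a))$. This correspondence is full and proper.

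Unitary equivalence with the correspondence of $(B,\tau'_1,\dots,\tau'_m)$ means that there are a \*-isomorphism $\alpha:A\to B$ and a unitary $U\in M_{m,n}(B)$ with
$$U\operatorname{diag}(\alpha\tau_i(a))=\operatorname{diag}(\tau'_j\alpha(a))\,U\qquad(a\in A).$$
This is unitary equivalence after a conjugation, as defined in [KR]. For $m=n=1$ it is outer conjugacy. Now apply Lemma 5.1 and Theorem C(1). ∎

**Example 5.2.** Katsoulis and Kribs left open whether every countable graph is an invariant for algebraic isomorphisms of its tensor algebra, or of its free semigroupoid algebra. It is not.

Let $G$ have vertices $1,2,3$, with countably infinitely many edges from $1$ to $2$ and from $2$ to $3$. Let $G'$ be $G$ with one extra edge from $1$ to $3$. As vector spaces,
$$\mathcal T_+(G)=\mathbb C^3\oplus H_1\oplus H_2\oplus(H_2\otimes H_1),$$
$$\mathcal T_+(G')=\mathbb C^3\oplus H_1\oplus H_2\oplus\big((H_2\otimes H_1)\oplus\mathbb C\big).$$
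Here $H_1=H_2=\ell^2$ and $\otimes$ is the Hilbert space tensor product. Both algebras are weakly closed, so they are also the free semigroupoid algebras.

Apart from the action of the vertex projections, the only nonzero products are $h_2h_1=h_2\otimes h_1$. Their linear span has infinite codimension in $H_2\otimes H_1$. So there is a linear bijection $H_2\otimes H_1\to(H_2\otimes H_1)\oplus\mathbb C$ fixing this span. Extended by the identity, it is an algebra isomorphism, although $G\not\cong G'$.

In particular, the corollary on graphs without loop edges at the end of [KK, §2] needs an additional finiteness hypothesis.

## 6. Hardy algebras

A *W\*-correspondence* over a von Neumann algebra $M$ is a self-dual correspondence with normal left action. Its *Hardy algebra* $H^\infty(X)$ is the weak\* closed algebra generated by $M$ and the creation operators on the self-dual Fock module [MS3].

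The Fourier projections $E_n$ are weak\* continuous contractions that separate points. For $|t|<1$, the map $\gamma_t=\sum t^nE_n$ is a contractive endomorphism.

We use three further standard facts.

* Bounded module maps between self-dual modules are adjointable, and those on a fixed module form a von Neumann algebra [Pa].
* Derivations of von Neumann algebras are inner [Sa].
* An automorphism of a Banach algebra at distance less than one from the identity is the exponential of a derivation [ZM].

Call an automorphism *inner* if it is conjugation by an invertible element. By the last two facts, the inner automorphisms of a von Neumann algebra form an open, hence closed, subgroup of its bounded automorphisms.

### Proof of Theorem D

A unitary equivalence induces a weak\* continuous isomorphism. Conversely, a weak\* continuous isomorphism is bounded and has a weak\* continuous inverse. Identify the two algebras through it, and use the notation of Section 3, with coefficient algebras $M$ and $N$. Put $\alpha=F|_M$ and $\beta=E|_N$, so that $\theta_0=\beta\alpha$. The proof of (3.4) is unchanged.

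**Step 1: the coefficient algebras.** Apply Lemma 2.3 to $H^\infty(X)$ and $J_n$, obtaining $c_n$ and $T_n$. If $c=1-\sup_nc_n$, then $c=cE(T_n)$ for all $n$. Every weak\* cluster point of $(T_n)$ lies in $\bigcap J_n=0$, so $c=0$. Choose orthogonal central projections $e_n\le c_n$ with sum $1$.

By (3.4), for $t<1$ close to $1$, the homomorphism $e_n\theta_t:M\to e_nM$ is at distance less than one from $a\mapsto e_na$. By Lemma 2.1, it is onto with kernel $(1-e_n)M$ for every $t\in\mathbb D$. Its restrictions to $e_nM$ form a norm continuous family of automorphisms. One of them is inner, so all are.

Thus $\theta_0$ is a direct product of inner automorphisms of the algebras $e_nM$. Their inverses are uniformly bounded by Lemma 2.1(a). So $\beta\alpha$ is an automorphism of $M$. By symmetry $\alpha\beta$ is an automorphism of $N$. Hence $\alpha$ and $\beta$ are isomorphisms.

By polar decomposition, $\alpha=\operatorname{Ad}h\circ\alpha_0$ and $\beta=\operatorname{Ad}k\circ\beta_0$, where $\alpha_0,\beta_0$ are \*-isomorphisms and $h\in N$, $k\in M$ are invertible. The \*-automorphism $\beta_0\alpha_0$ is inner on each $e_nM$. It is therefore implemented by a unitary on each $e_nM$, and so by a unitary in $M$. Absorbing this unitary into $k$, we may assume that $\beta_0=\alpha_0^{-1}$.

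**Step 2: bimodule maps with dense range.** Let $R=\alpha^{-1}F$. This is a weak\* continuous homomorphism onto $M$ that fixes $M$ and has kernel $J$. Define
$$\Lambda(T)=F_1(T-R(T)),\qquad V=\Lambda|_X:X\to Y .$$
For $T\in J$ and $a,a'\in M$ we have $F_1(aTa')=\alpha(a)F_1(T)\alpha(a')$. Hence $V(axa')=\alpha(a)V(x)\alpha(a')$.

The algebra generated by $M$ and $X$ is spanned by $M$, the elements $x-R(x)$, and products of two or more such elements. The map $\Lambda$ annihilates $M$ and $J^2$, and it sends $x-R(x)$ to $Vx$. So it maps this weak\* dense algebra into $V(X)$. Since $\Lambda$ is weak\* continuous and fixes $Y$, the space $V(X)$ is weak\* dense in $Y$.

Regard $Y$ as a correspondence over $M$ through $\alpha_0$. Then $x\mapsto h^{-1}V(x)h$ is a bounded $M$-bimodule map $X\to Y$ whose range has zero orthogonal complement. By symmetry, and because $\beta_0=\alpha_0^{-1}$, there is also such a map $Y\to X$.

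**Step 3: comparison.** The bounded bimodule endomorphisms of $X\oplus Y$ form a von Neumann algebra containing the coordinate projections $p_X$ and $p_Y$. The polar decompositions of the two maps from Step 2 give $p_Y\precsim p_X$ and $p_X\precsim p_Y$. By the Schröder–Bernstein theorem for projections, $p_X$ and $p_Y$ are equivalent. A partial isometry implementing this equivalence is a unitary bimodule map from $X$ onto $Y$. ∎
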